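\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\AH}{AH}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
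\newcommand{\Eo}{\mathcal{E}^{\circ}}
\newcommand{\bad}{\mathfrak{S}}

\begin{document}

\title{Points of infinite order and class invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $K$ be a number field, let $S=\Spec(\OO_K)$, and let $E$ be an elliptic curve over $K$ with semi-stable reduction. We identify $E$ with its dual, and write $\Eo$ for the identity component of its N\'eron model over $S$. Division of a point by an integer $n$ produces a torsor, whose Galois module structure is recorded by a line bundle (see \cite{w}). This gives the \emph{class-invariant homomorphism}
\[
\psi_n:E(K)\longrightarrow\pic(\Eo[n])
\]
of Taylor \cite{t}, which Gillibert \cite{g1,g2} extended to the semi-stable case. Geometrically, $\psi_n(x)$ is the restriction to $\Eo[n]$ of the line bundle of degree zero defined by $x$ (see \cite{a1} and \cite[Remarque 3.4]{g2}).

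When $n$ is prime to $6$, the map $\psi_n$ vanishes on torsion points. This was proved by Srivastav and Taylor \cite{st}, Agboola \cite{a2} and Pappas \cite{p} for good reduction, and by Gillibert \cite[Th\'eor\`eme 1.1]{g2} in the present setting. We are concerned with the converse: must a point of infinite order have non-trivial class invariants? For a prime $p$, this leads one to study the kernel of
\[
\Psi_p=\varprojlim\psi_{p^n}:E(K)\otimes\Z_p\longrightarrow\varprojlim\pic(\Eo[p^n]).
\]
Following an analogy of Cassou-Nogu\`es and Taylor \cite{cnt}, Gillibert \cite[Remarque 1.5]{g2} suggests that the injectivity of $\Psi_p$ on points of infinite order is related to the $p$-adic Birch and Swinnerton-Dyer conjecture.

Earlier work on this question is of two kinds. Agboola and Taylor \cite{at} use Iwasawa theory to study the kernel for curves with complex multiplication at ordinary primes, under further hypotheses; the connection with universal norms and $p$-adic heights is pursued in the preprints \cite{a3,a4}. On the other hand, injectivity modulo torsion is known once the line bundles are equipped with metrics (\cite{ap}, \cite[Th\'eor\`eme 1.3]{g2}), but this says nothing about $\Psi_p$ itself. We know of no earlier unconditional injectivity theorem for $\Psi_p$ in the absence of complex multiplication. We prove the following (paragraph \ref{inj}).

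\begin{thm}\label{intro1}
Suppose that $E$ is the base change of an elliptic curve over $\Q$ without complex multiplication. Let $p\geq5$ be a prime, unramified in $K$, at which that curve has good supersingular reduction. If $x\in E(K)\otimes\Z_p$ and $\Psi_p(x)$ has finite order, then $x$ vanishes in the $p$-adic completion of $E(K_v)$ for every place $v$ above $p$.

In particular, $\Psi_p$ is injective on $E(K)$ modulo torsion: if $x\in E(K)$ has infinite order, the order of $\psi_{p^n}(x)$ tends to infinity with $n$.
\end{thm}

Nothing is assumed about the rank, the Tate--Shafarevich group or $p$-adic heights. Since supersingular primes exist by Elkies' theorem, we obtain the converse of the vanishing theorem (paragraph \ref{tors}).

\begin{thm}\label{intro2}
Suppose that $E$ has rational $j$-invariant and no complex multiplication. For $x\in E(K)$, the following are equivalent:
\begin{enumerate}
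\item[(i)] $x$ is a torsion point;
\item[(ii)] $\psi_n(x)=0$ for all $n$ prime to $6$;
\item[(iii)] the classes $\psi_n(x)$, for $n$ prime to $6$, have bounded order.
\end{enumerate}
\end{thm}

\begin{rmq}
Semi-stability serves only to define $\psi_n$ over the whole of $S$. We prove Theorem \ref{intro1} over any open set of good reduction containing the primes above $p$. If $K=\Q$ and $E(\Q)$ has rank one, the theorem shows that $\Psi_p$ is injective on all of $E(\Q)\otimes\Z_p$. In general we do not decide what happens to the elements of $E(K)\otimes\Z_p$ which are locally trivial above $p$, and we prove nothing at ordinary primes.
\end{rmq}

Here is the plan of the proof. A point in the kernel of $\Psi_p$ yields power series on the formal group whose values at all torsion points are $p$-adic combinations of logarithms of global units. Hilbert reciprocity then gives relations which are sums over the places above $p$ of the division tower. The main step, Theorem \ref{gen}, is local. It shows that these relations hold place by place. To prove it we attach to each place a dihedral covering of a perfectoid disc, and tell the places apart by their branch points. The separate relations force the global units to be too small at a small set of places, which contradicts a theorem of Waldschmidt.

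The coverings come from the multiplication of sections on the Fargues--Fontaine curve, studied by Fargues \cite{f}. Breuil, Herzig, Hu, Morra and Schraen \cite{bhhms} use this map as a pro-\'etale torsor over the boundary of our disc. We use its ramification in the interior.

\section{Power series and Kummer classes}

Throughout, $p\geq5$ is prime, $q=p^2$, $\varpi=-p$, $k=\mathbf F_q$, $\oo=W(k)$ and $L=\oo[1/p]$. We write $\Gamma=\oo^\times=\mu\times\Gamma_1$, where $\Gamma_1=1+p\oo$ and $\mu$ is identified with $k^\times$. A bar denotes reduction modulo $p$. Let $G=\mathrm{Aut}_{\Z_p}(\oo)\simeq\mathrm{GL}_2(\Z_p)$, let $G_n$ be its congruence subgroup of level $p^n$, and let $N=\Gamma\rtimes\Gal(L/\Q_p)\subset G$.

We write $\KK_t$ for the perfectoid field $k(\!(t^{1/p^\infty})\!)$, $\KK_t^\circ$ for its ring of integers, $\KK_t^-$ for the series which are odd in $t$, and $\varphi_t$ for the $k$-linear substitution $t\mapsto t^q$; likewise for a second variable $s$. Continuous maps from $\Sigma$ to $M$ are denoted by $C(\Sigma,M)$, and the $p$-adic completion of a group $M$ by $M^\wedge$.

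\subsection{The trace operator}
Let $\FF$ be the formal group over $\Z_p$ with logarithm $\sum_{i\geq0}\varpi^{-i}X^{q^i}$. It is the formal group of every elliptic curve over $\Z_p$ with supersingular reduction \cite{h}. Over $\oo$ it is a Lubin--Tate group for $\varpi$, and $[\zeta]X=\zeta X$ for $\zeta\in\mu$.

Choose torsion points $P_n$ with $P_0=0\neq P_1$ and $[\varpi]P_{n+1}=P_n$, and put $L_n=L(P_n)$. We identify $\FF[p^\infty]$ with $L/p\oo$ by $P_n\mapsto\varpi^{1-n}$. Then $G$ acts on $\FF[p^\infty]$, and $\Gal(L_\infty/\Q_p)=N$, $\Gal(L_\infty/L)=\Gamma$. The field $L_\infty$ contains $\mu_{p^\infty}$, and its tilt is $\KK_t$, with $\gamma\in\Gamma$ acting by $t\mapsto[\gamma]t$. We have an isomorphism
\[
\OO_{L_\infty}/p\simeq\KK_t^\circ/t^{q-1},\qquad b\mapsto b^\flat,
\]
which sends the torsion point $a\in L/p\oo$ to $[a]t$.

For a function $F$ on $\FF[p^\infty]$ put
\[
(\Tr F)(P)=\sum_{[\varpi]Q=P}F(Q),\qquad\vartheta=\varpi^{-1}\Tr.
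\]
The trace $\OO(\FF[p])\to\Z_p$ has image $p\Z_p$, so $\vartheta$ preserves $\Z_p[[X]]$. Let $\DD$ be the direct limit of the $\oo$-duals of the rings $\OO(\FF[p^n])\otimes\oo$, and let $\DD_\infty$ be the direct limit of $\DD\to\DD\to\cdots$ along the transpose of $\vartheta$. These are flat $\oo$-modules. We let $\gamma\in\Gamma$ act on them by $[\gamma^{-1}]_*$.

\subsection{A generation theorem}\label{kummer}
Let $L'/L$ be unramified of degree $d$, with integers $\oo'$ and residue field $k'$. Let $\XX$ be the part of $(L'L_\infty)^{\times\wedge}$ on which $-1\in\Gamma$ acts by inversion. It is torsion-free. Put
\[
\VV=\Hom_{\Z_p[\Gal(L'/L)]}(\oo',\XX).
\]
This is an $\oo$-module through $\oo'$, and is isomorphic to $\XX^2$ as a $\Gamma$-module. Define an $\oo$-linear equivariant map $\kappa:\OO_{L_\infty}\to\VV$ by letting $\kappa(a)(b)$ be the component in $\XX$ of $\exp(pab)$. For $r\geq1$ consider the discrete module
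\[
\TT_r=(\VV\otimes_\oo\DD_\infty/p^r)^\Gamma.
\]
Evaluation at $P\in\FF[p^\infty]$ is an invariant element of $\OO_{L_\infty}\otimes_\oo\DD$. Applying $\kappa$ and the $j$-th map $\DD\to\DD_\infty$ ($j\geq0$), we obtain $\kappa_j(P)\in\TT_r$.

These are universal Kummer classes. A sequence of odd series $H_j\in\oo'[[X]]$ with $\vartheta H_{j+1}=H_j$ defines a linear map $\DD_\infty\to\oo'$, and so a homomorphism
\begin{equation}\label{spec}
\TT_r\longrightarrow\XX/p^r,\qquad\kappa_j(P)\longmapsto\exp(pH_j(P)).
\end{equation}

Call a compact set $\Sigma\subset G$ a \emph{transversal} if its elements lie in distinct cosets $Ng$, and any two of them in the same coset $NG_1g$ are congruent modulo $p$. In the application, $\Sigma$ will be a set of places.

\begin{thm}\label{gen}
For every transversal $\Sigma$ and every $r$, the group $C(\Sigma,\TT_r)$ is generated by the functions $g\mapsto\kappa_j(gP)$, where $j\geq0$ and $P\in\FF[p^\infty]$.
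\end{thm}

By flatness the sequence $0\to\TT_{r-1}\xrightarrow{p}\TT_r\to\TT_1$ is exact. By induction it is therefore enough to treat $r=1$. We make this case explicit now, and prove it in Section \ref{cover}.

\subsection{Reduction modulo $p$}\label{modp}
Let $C$ be a complete algebraically closed non-archimedean field over $k$, and let $\BB$ be its Fargues--Fontaine ring, with Frobenius $\varphi$. Let $\AH$ be the Artin--Hasse exponential. We use two results of \cite[\S4.4 and Th\'eor\`eme 6.2.1]{ff}.
\begin{enumerate}
\item[(a)] The map $\ell(a)=\sum_{i\in\Z}\varpi^{-i}[a^{q^i}]$ is an $L$-linear bijection from $\FF(\mathfrak m_C)$ to $\BB^{\varphi^2=\varpi}$. The map $\log[\,\cdot\,]$ is an isomorphism from $1+\mathfrak m_C$ to $\BB^{\varphi=p}$, and $\log[\AH(a)]=\sum_{i\in\Z}p^{-i}[a^{p^i}]$.
\item[(b)] A non-zero element of $\BB^{\varphi^2=q}$ is a product of two elements of $\BB^{\varphi^2=\varpi}$, which are unique up to order and up to $L^\times$.
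\end{enumerate}
Put
\[
w_n=t^{p^n}s^{p^{-n}},\qquad\epsilon(t,s)=\prod_{n\in\Z}\AH(w_n)^{(-1)^n}.
\]
Multiplying out the series in (a) gives
\begin{equation}\label{weil}
\log[\epsilon(t,s)]=(1+\varphi/p)\bigl(\ell(t)\ell(s)\bigr).
\end{equation}
Hence $\epsilon$ is bimultiplicative for the group law of $\FF$, and $\epsilon([a]t,s)=\epsilon(t,[a]s)$ for $a\in L$.

\begin{lem}\label{dist}
The map $\delta\mapsto s^{-p}\delta(\epsilon(X,s))$ identifies $\DD/p$ with $s^{-p}\KK_s^\circ/\KK_s^\circ$. The transpose of $\vartheta$ becomes $c\varphi_s^{-1}$ for some $c\in k^\times$. Thus $\DD_\infty/p\simeq\KK_s/\KK_s^\circ$, and $\gamma\in\Gamma$ acts as $\bar\gamma^{-p}$ times the substitution $s\mapsto[\gamma^{-1}]s$.
\end{lem}

\begin{proof}
Modulo $s^p$, the series $\epsilon(X,s)$ is a power series in $X$ and a character of $\FF$. So it defines a ring homomorphism $\DD/p\to\KK_s^\circ/s^p$, which maps the dual of $k[X]/X^{q^n}$ into $k[s^{p/q^n}]/s^p$. The coefficient of $X^{p^i}$ is $\pm s^{p^{-i}}$ plus a polynomial in $s^{p^{1-i}}$, so the latter map is onto. Both sides have dimension $q^n$, so it is bijective.

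Under this isomorphism $[a]_*$ is the substitution $s\mapsto[a]s$; in particular $[\varpi]_*=\varphi_s$. The distribution $\delta_0:F\mapsto\varpi^{-1}\sum_{P\in\FF[p]}F(P)$ reduces to a non-zero translation-invariant element of $k[s^{1/p}]/s^p$, that is, to some $cs^{p-1/p}$. The transpose of $\vartheta$ sends $[\varpi]_*\delta$ to $\delta_0\delta$, which gives the second assertion. The last follows from $[\gamma]s\equiv\bar\gamma s$ modulo $s^q$.
\end{proof}

\begin{lem}\label{as}
There is a $k$-linear isomorphism $\VV/p\simeq\KK_t^-/(\varphi_t^d-1)$ which sends $\kappa(a)$ to the odd part of $t^{-p-1}a^\flat$. Under it, $\gamma$ acts as $\bar\gamma^{p+1}$ times the substitution $t\mapsto[\gamma]t$. As a $\Gamma_1$-module, $\VV/p$ is a direct sum of copies of $C(\Gamma_1,k)$.
\end{lem}

\begin{proof}
By tilting and Artin--Schreier theory, $\XX/p$ is the twist by $\mu_p$ of the quotient of $k'\otimes_k\KK_t^-$ by the elements $z^p-z$. This quotient is $\bigoplus k't^{-i}$, over the odd integers $i>0$ prime to $p$, and $\gamma$ acts on $\mu_p$ by $\bar\gamma^{p+1}$. The map $a\mapsto(b\mapsto ab)$ sends $\alpha t^{-ip^n}$, with $\alpha\in k$, to $b\mapsto(\alpha b)^{p^{-n}}t^{-i}$. Every additive endomorphism of $k'$ commuting with $\Gal(k'/k)$ is uniquely of the form $b\mapsto\sum_{n=0}^{2d-1}(\alpha_nb)^{p^{-n}}$ with $\alpha_n\in k$. So we obtain an isomorphism $\KK_t^-/(\varphi_t^d-1)\to\VV/p$.

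Let $\pi^{p-1}=-p$. Then $\pi\in\oo^\times P_1^{p+1}$, since $\pi$ is an eigenvector of $\Gal(L_1/L)$. If $(1+\pi z)^p=\exp(pa)$ with $a$ integral, the binomial formula gives $|z|^p\leq|\pi|^{-1}$ and $z^p-z\equiv-a/\pi$ modulo the maximal ideal. As $|p|<|\pi|$, the Galois modules $\{|z|\leq|\pi|^{-1}\}/\{|z|<1\}$ formed in $\mathbf C_p$ and in its tilt are identified, compatibly with $p$-th powers. Thus the Kummer cocycle of $\exp(pa)$ is the Artin--Schreier cocycle of a fixed $k^\times$-multiple of $t^{-p-1}a^\flat$. We absorb this constant in the isomorphism.

Finally, $\Gamma_1$ has cohomological dimension $2$. By the Hochschild--Serre spectral sequence, $H^1(\Gamma_1,H^1(L'L_\infty,\mu_p))$ is therefore a subquotient of $H^2(L'L_1,\mu_p)=\Z/p$, on which $-1\in\Gamma$ acts trivially. Hence $H^1(\Gamma_1,\VV/p)=0$. For a discrete representation of a pro-$p$ group over $k$, this is equivalent to the last assertion.
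\end{proof}

From now on $\Gamma$ acts on series in $t$ and $s$ by $(t,s)\mapsto([\gamma]t,[\gamma^{-1}]s)$. Put
\[
\HH=\KK_t^-/(\varphi_t^d-1)\otimes_k\KK_s/\KK_s^\circ,\qquad\xi(\gamma)=\bar\gamma^{-1},\qquad\eta=t^{-p-1}s^{-p}.
\]
For a series $h=\sum h_{ab}t^as^b$, let $\cl(h)\in\HH$ be the class of the sum of its terms with $a<0$, $b<0$ and $a$ odd (the exponents lie in $\Z[1/p]$). The two lemmas identify $\TT_1$ with the eigenspace $\HH^\xi$, and give
\begin{equation}\label{kappa}
\kappa_j(a)=c^{-j}\varphi_s^j\cl\bigl(\eta\,\epsilon([a]t,s)\bigr)\qquad(a\in L).
\end{equation}
Now $\varphi_t\varphi_s$ is the $q$-th power map, and $\varphi_t^d=1$ on $\HH$. Therefore
\begin{equation}\label{kappa2}
\kappa_j(a)=\cl\bigl(\eta^{q^j}\epsilon([q^ja]t,s)\bigr)\qquad\text{if }d(q-1)\text{ divides }j.
\end{equation}

\section{A dihedral covering}\label{cover}

We use the following facts about affinoid perfectoid spaces from \cite{sc}. A morphism which is bijective on all $(C,C^+)$-points is an isomorphism (Lemma 5.4). A $v$-torsor under a profinite group is the limit of its finite \'etale quotients (Lemma 10.13). Finite \'etale coverings of a cofiltered limit, and their morphisms, come from a finite level (Proposition 6.4). The higher $v$-cohomology of $\OO^+$ is almost zero (Proposition 8.8).

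\subsection{The multiplication map}
For $I=[\beta,\beta']$, let $\ZZ_I$ be the perfectoid annulus $|t|^{\beta'}\leq|s|\leq|t|^\beta$ over $\KK_s$, with its supremum norm. The map $\cl:\OO(\ZZ_I)\to\HH$ is equivariant, is compatible with restriction, and kills the functions of norm at most $1$. Put
\[
\A=\ZZ_{[1/p,p]},\qquad\CC_+=\ZZ_{\{p\}},\qquad\CC_-=\ZZ_{\{1/p\}}.
\]
The group $\tilde\Gamma=\Gamma\rtimes\langle\iota\rangle$ acts on $\A$, where $\iota$ exchanges $t$ and $s$. The quotient $\Pi=\tilde\Gamma/\Gamma_1$ is dihedral, with rotation subgroup $\mu$.

Fix $\zeta\in\mu$ outside $\Z_p$. Let $\mathcal R=\mathbf F_p[[z_1^{1/p^\infty},z_2^{1/p^\infty}]]$. We view $\mathcal R$ as a completion of the group algebra of the additive group $L$, the group elements $1$ and $\zeta$ being $\AH(z_1)$ and $\AH(z_2)$. For $g\in G$, let $m_g^*:\mathcal R\to\OO(\ZZ_I)$ send the group element $a$ to $\epsilon([ga]t,s)$, and write $m=m_1$. Define $Y_0,Y_1\in k\otimes\mathcal R$ by $z_1=Y_0+Y_1$ and $z_2=\zeta Y_0+\zeta^pY_1$. Let $l_1,l_2\in k$ be the reductions of $g(1),g(\zeta)$. Since $\AH$ agrees with $\exp$ below degree $p$, we have, modulo products of $p$ of the $w_n$,
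\begin{equation}\label{lead}
\begin{gathered}
m^*Y_0\equiv\sum_{n\text{ even}}w_n,\qquad m^*Y_1\equiv-\sum_{n\text{ odd}}w_n,\\
m_g^*z_i\equiv l_i\,m^*Y_0+l_i^p\,m^*Y_1.
\end{gathered}
\end{equation}
In particular the first two formulas hold for $m_g$ when $g\in G_1$.

Let $D=\{|Y_1|\leq|Y_0|\neq0\}$. This is the perfectoid unit disc with coordinate $Y_1/Y_0$ over the perfection of $k(\!(Y_0)\!)$, and it is stable under $G_1$. Let $\partial D=\{|Y_1|=|Y_0|\}$. For $g\in G_1$ we obtain a $\tilde\Gamma$-invariant morphism $m_g:\A\to D$, with $m_g^{-1}(\partial D)=\CC_+\sqcup\CC_-$.

Topological statements below refer to Berkovich spaces. Let $\tilde\Delta\subset\A$ be the compact set of the points $s=[a]t$ with $a\in\Gamma$, and put $\Delta_g=m_g(\tilde\Delta)$.

\begin{lem}\label{torsor}
We have $m^{-1}(\Delta_1)=\tilde\Delta$. Let $\Sigma_0\subset G_1$ be compact, and let $U\subset D$ be a rational subset which meets no $\Delta_g$ with $g\in\Sigma_0$. Then the map $\Sigma_0\times\A\to\Sigma_0\times D$ given by the $m_g$ is a pro-\'etale $\tilde\Gamma$-torsor over $\Sigma_0\times U$.
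\end{lem}

\begin{proof}
By (a), a $C$-point of $\mathcal R$ is a $\Q_p$-linear map $L\to\BB^{\varphi=p}$. Since $\varphi/p$ is a semilinear involution of $\BB^{\varphi^2=q}$, such a map is $a\mapsto(1+\varphi/p)(ab)$ for a unique $b\in\BB^{\varphi^2=q}$. By (\ref{weil}), $m(t,s)$ corresponds to $b=\ell(t)\ell(s)$. By (b), the pairs $(t,s)$ above a non-zero point form one orbit of $L^\times\rtimes\langle\iota\rangle$.

The element $p$ divides $\log|s|/\log|t|$ by $p^4$. By (\ref{lead}), $|Y_1|>|Y_0|$ when this ratio lies strictly between $p$ and $p^3$. When it equals $p^{\pm1}$, the elements $Y_1/Y_0$ and $-w_{\pm1}/w_0$ have the same residue. It follows that each fibre of $\A(C,C^+)\to D(C,C^+)$ is one orbit of $\tilde\Gamma$. This orbit is free unless $s\in[\Gamma]t$. The same holds for $m_g$, which is $m$ followed by an automorphism of $D$.

So the inverse image $X$ of $\Sigma_0\times U$ is a $v$-cover, and $\tilde\Gamma\times X\to X\times_{\Sigma_0\times U}X$ is bijective on $(C,C^+)$-points. The facts recalled above finish the proof.
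\end{proof}

\begin{lem}\label{branch}
For $g\in G_1$, the set $\Delta_g$ consists of points of type $1$ or $4$ of the open disc $|Y_1|<|Y_0|$. If $\Gamma_1g\neq\Gamma_1g'$, then $\Delta_g$ and $\Delta_{g'}$ are disjoint.
\end{lem}

\begin{proof}
The completed residue field of a point of $\Delta_g$ embeds in $\KK_t$, which excludes types $2$ and $3$. At $s=[a]t$, the leading terms of $m_g^*Y_0$ and $m_g^*Y_1$ are $\bar at^2$ and $-2\bar a^pt^{p+1/p}$. So $|Y_1|<|Y_0|$ there, and $Y_1^p/Y_0^{(q+1)/2}$ has residue $-2\bar a^{(1-q)/2}$.

For the second assertion we may take $g'=1$. Suppose that $m_g(t,[a]t)=m(t',[a']t')$ over some field $C$. By the residue just computed, $a'=aa_0^2$ with $a_0\in\Gamma$. We can write $g(b)=\alpha^2b+\varphi(\beta b)$ with $\alpha\in\Gamma_1$ and $\beta\in p\oo$, and $\beta\neq0$ since $g\notin\Gamma_1$. In $\BB^{\varphi^2=q}$ the equality of the two points reads
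\[
a\bigl(a_0\ell(t')-\alpha\ell(t)\bigr)\bigl(a_0\ell(t')+\alpha\ell(t)\bigr)=p^{-1}\beta\varphi(a)\,\ell(t^p)^2.
\]
By (b), both factors in brackets lie in $L\,\ell(t^p)$, and hence so does $\ell(t)$. This is impossible, because $L^\times$ multiplies valuations in $\FF(\mathfrak m_C)$ by even powers of $p$.
\end{proof}

By \emph{holes} we mean finitely many disjoint discs $\{|f_i|\leq r_i\}$ inside $|Y_1|<|Y_0|$, where $f_i$ is an irreducible polynomial in $Y_1/Y_0$ over $k(\!(Y_0)\!)$ and $r_i\in|Y_0|^{\Q}$. We then put
\[
V=\bigcup_i\{|f_i|\leq r_i\},\qquad U=\bigcap_i\{|f_i|\geq r_i\},\qquad W=U\cap V.
\]
The holes \emph{surround} a set if that set does not meet $U$. Points of type $1$ or $4$ have neighbourhood bases of discs, and two discs are nested or disjoint. So a compact set of such points is surrounded by holes subordinate to any given open covering. Polynomials are dense in $\OO(V)$, and $\OO(U)$ is dense in $\OO(W)$.

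Almost vanishing has two consequences, for any $\delta>0$.
\begin{enumerate}
\item[(V1)] A function of norm $<\delta$ on the inverse image of $W$, in $\A$ or in $\Sigma_0\times\A$, is a difference of functions of norm $<\delta$ on the inverse images of $U$ and $V$.
\item[(V2)] On the inverse image under $m$ of a rational subset not meeting $\Delta_1$, a continuous $1$-cocycle of $\Gamma_1$ of norm $<\delta$ is the coboundary of a function of norm $<\delta$.
\end{enumerate}

Near the boundary the covering is explicit. Put $\lambda_0=-Y_0^{p^3-p-1}Y_1^p$. On $\ZZ_I$ with $I\subset\,]1,p]$, and for $g\in G_1$, the dominant terms of $m_g^*Y_0$ and $m_g^*Y_1$ are $w_0$ and $-w_1$. Hence $\eta^{q-1}m_g^*\lambda_0$ is a principal unit, and we can define
\[
e_g=\eta\,(\eta^{q-1}m_g^*\lambda_0)^{-1/(q-1)},\qquad\text{so that}\quad e_g^{q-1}=m_g^*\lambda_0^{-1}.
\]
The quotient $\gamma e_g/e_g$ is a $(q-1)$-th root of unity with residue $\xi(\gamma)$, so it equals $\xi(\gamma)$. Thus, on the side of $\CC_+$, the quotient by $\Gamma_1$ is the Kummer covering $e^{q-1}=\lambda_0^{-1}$. In particular
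\begin{equation}\label{eig}
\OO(\CC_+)^\xi=e_g\,m_g^*\OO(\partial D).
\end{equation}

\subsection{Invariant classes}
Put $\TT'=\cl(\OO(\CC_+)^\xi)$. We show that $\TT'$ and its translates under $\varphi_t$ span $\TT_1$.

\begin{lem}\label{cobound}
Every continuous cocycle $\Gamma_1\to\OO(\A)$ is a uniform limit of coboundaries.
\end{lem}

\begin{proof}
Let $(h_\gamma)$ be a cocycle, and let $\delta>0$. Restriction to $\tilde\Delta$ is a map $\OO(\A)\to C(\Gamma,\KK_t)$, with dense image by the Stone--Weierstrass theorem. An element $\gamma\in\Gamma_1$ acts on the variable in $\Gamma$ through multiplication by $\gamma^{-2}$, so the target is coinduced. After subtracting a coboundary we may thus assume that $|h_\gamma|<\delta$ on $\tilde\Delta$ for all $\gamma$. By compactness and Lemma \ref{torsor}, the same holds above $V$ for suitable holes surrounding $\Delta_1$.

By (V2), $h_\gamma=(\gamma-1)b$ above $U$, and above $W$ the function $b$ is within $\delta$ of a function on $m^{-1}(W)/\Gamma_1$. Since $m^{-1}(U)/\Gamma_1$ is finite \'etale over $U$, its functions are dense in those on $m^{-1}(W)/\Gamma_1$. So we may assume that $|b|<\delta$ above $W$. Write $b=b_U-b_V$ there, as in (V1). Then $b-b_U$ and $-b_V$ glue to a function on $\A$, whose coboundary is within $\delta$ of $(h_\gamma)$.
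\end{proof}

\begin{prop}\label{inv}
We have $\TT_1=\sum_{j\in\Z/d}\varphi_t^j\TT'$.
\end{prop}

\begin{proof}
Let $\hat\HH=\KK_t^-/(\varphi_t^d-1)\mathbin{\hat\otimes}_k\KK_s$, the first factor being discrete. Let a superscript $-$ denote the part which is odd in $t$. As $\varphi_t$ is an isometry from $\OO(\CC_-)$ to $\OO(\CC_+)$, we have an equivariant complex
\[
0\to(\OO(\A)^-)^{\Z/d}\xrightarrow{\ \partial\ }(\OO(\CC_+)^-)^{\Z/d}\to\hat\HH\to0,
\]
with maps $(h_j)\mapsto(h_j|_{\CC_+}-\varphi_t(h_{j+1}|_{\CC_-}))$ and $(h_j)\mapsto\sum\varphi_t^jh_j$.

This complex is exact, and $\partial$ is an isometry. To see this, decompose it along the chains formed by the monomials $t^{aq^n}s^b$ in position $j-n$, for $n\in\Z$. On a chain, $\partial$ sends each monomial to its difference with the next. The norms on $\CC_+$ are monotone in $n$ and tend to $|s^b|$ as $n\to-\infty$. If $a>0$, they tend to $0$ as $n\to+\infty$, and $\partial$ is a bijective isometry. If $a<0$, only finite sums converge, and $\partial$ is an isometry whose cokernel is a line with generator of norm $|s^b|$.

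By the last assertion of Lemma \ref{as}, an element of $\HH^{\Gamma_1}$ lifts to $\hat\HH^{\Gamma_1}$. Lift it further to an element $h$ of the middle term. Then $(\gamma-1)h$ is the image under $\partial$ of a cocycle. By Lemma \ref{cobound} we can choose $h$ so that this cocycle has norm $<1$. By (V2), $h$ is then the sum of an invariant element and an element killed by $\cl$. It remains to take the $\xi$-eigenspace for $\mu$.
\end{proof}

\subsection{Separation of places}

\begin{prop}\label{sep}
Let $\Sigma_0\subset G_1$ be a transversal. Every function in $C(\Sigma_0,\TT')$ has the form $g\mapsto\cl(e_g\,m_g^*\lambda)$ with $\lambda\in\OO(\partial D)$.
\end{prop}

\begin{proof}
Let $\mathcal N$ be the space of functions of this form. By (\ref{eig}), evaluation at any $g$ maps $\mathcal N$ onto $\TT'$. So it suffices to show that $\mathcal N$ is stable under multiplication by the characteristic function $1_J$ of every open and closed set $J\subset\Sigma_0$.

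Fix $n$, and put $\pi_F=Y_0^{1/p^n}$, $F=k(\!(\pi_F)\!)$ and $y=(Y_1/Y_0)^{1/p^n}$. Let $\mathcal N_n$ be the subspace given by $\lambda\in F\langle y^{\pm1}\rangle$. Since $\mathcal N=\bigcup\mathcal N_n$, we may work with $\mathcal N_n$. The sets $J$ with $1_J\mathcal N_n\subset\mathcal N_n$ form a Boolean algebra, so we need only find one which separates two given points $g_1\neq g_2$. In the rest of the proof, subsets of $D$ are regarded as rigid spaces over $F$ with coordinate $y$. They have the same finite \'etale coverings as their perfections.

\smallskip
\emph{Step 1: the coverings.} By Lemma \ref{branch}, there are holes surrounding $\bigcup_{g\in\Sigma_0}\Delta_g$, none of which meets both $\Delta_{g_1}$ and $\Delta_{g_2}$. Choose $\rho<1$ close to $1$, so that $V\subset\{|y|<\rho\}$, and put
\[
T=\{\rho\leq|y|\leq1\},\qquad U^\circ=\{|y|<1\}\setminus V,\qquad T^\circ=T\cap U^\circ.
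\]
Divide the torsor of Lemma \ref{torsor} by $\Gamma_1$. There is a finite partition of $\Sigma_0$ into open sets $J$, over each of which this quotient is $J\times U_J$ for a $\Pi$-torsor $U_J\to U$. Above $T$, the torsor $U_J$ has two components, on the sides of $\CC_+$ and $\CC_-$. Refining the partition, we may assume that the first is $T[e]=\{e^{q-1}=\lambda_0^{-1}\}$, with $e$ pulling back to $e_g$. We extend $e$ by zero to the second. As $\lambda_0$ is a constant times $y^{p^{n+1}}$, the covering $T^\circ[e]$ is geometrically connected.

Let $U_J^+$ be the connected component of $U_J|_{U^\circ}$ containing $T^\circ[e]$. Let $\mathcal K$ and $\mathcal K_J$ be the fraction fields of $\OO(U^\circ)$ and $\OO(U_J^+)$. We view them all inside the fraction field of $\OO(T^\circ[e])$. Then $\mathcal K_J/\mathcal K$ is Galois, with group $\mu$ or $\Pi$.

\smallskip
\emph{Step 2: if $g_i\in J_i$, then $\mathcal K_{J_1}\neq\mathcal K_{J_2}$.} Otherwise, taking integral closures, we find $U_{J_1}^+\simeq U_{J_2}^+$. Extend scalars to a complete algebraically closed field. There, a Galois \'etale covering of a disc of degree prime to $p$ is trivial \cite[\S6.3]{be}. Each hole misses $\Delta_{g_i}$ for some $i$, and then $U_{J_i}$ extends over that hole by Lemma \ref{torsor}. So $U_{J_1}^+$ is trivial over a thin annulus around each disc of $V$. Gluing in trivial torsors, we extend it to the disc $|y|<1$. It is therefore trivial, which contradicts the connectedness of $T^\circ[e]$.

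\smallskip
\emph{Step 3: Cauchy transforms.} Let $\nu$ be a $k$-linear form on $C(\Sigma_0,\HH)$ which kills $\mathcal N_n$. A function $h$ on $U_J|_{\partial D}$ pulls back to $J\times\CC_\pm$, and we put
\[
\omega_J(h)=\nu\bigl(1_J\cdot(\cl(h|_{\CC_+})-\cl(h|_{\CC_-}))\bigr).
\]
This is zero if $\|h\|<1$. It is also zero if $h\in\OO(U_J)$ and $|h|<1$ above $W$. Indeed, by (V1), $h$ then differs by a function of norm $<1$ from a function on $J\times\A$, for which the two classes agree.

It follows that $\tilde\omega_J(h)=\sum_{i\in\Z}\omega_J(\pi_F^{-i}h)\pi_F^i$ is an $F$-linear form, bounded by the norm of $h$ above $\partial D$. On $\OO(U_J)$ it is also bounded by the norm above $W$. Now put
\[
\hat\omega_J(h)=\sum_{i\in\Z}\tilde\omega_J(y^{-i}h)\,y^i.
\]
This is a Laurent series with bounded coefficients, and $\hat\omega_J$ is $\OO(\partial D)$-linear. The terms with $i>0$ converge for $|y|<1$. If $h\in\OO(U_J)$, the form $f\mapsto\tilde\omega_J(fh)$ on $F[y]$ extends continuously to $\OO(V)$. Its value at $f=a/(a-y)$ is an analytic function of $a\in\mathbf P^1\setminus V$, whose expansion at infinity is given by the terms with $i\leq0$. So $\hat\omega_J(h)$ converges on $T^\circ$ and extends to $U^\circ$.

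We have obtained an $\OO(U)$-linear map $\OO(U_J)\to\OO(U^\circ)$. As $U_J\to U$ is finite \'etale, it has the form $h\mapsto\mathrm{tr}(h\,\Xi_J)$ for a function $\Xi_J$ on $U_J|_{U^\circ}$. By linearity the same formula holds on $T^\circ$ for functions $h$ on $U_J|_T$. In particular
\[
\hat\omega_J(e)=(q-1)\,e\,\Xi_J',
\]
where $\Xi_J'\in\mathcal K_J$ is the component of $\Xi_J|_{U_J^+}$ on which $\mu$ acts by $\xi^{-1}$.

\smallskip
\emph{Step 4: conclusion.} For a union $J'$ of parts $J$, the form $\nu$ kills $1_{J'}\mathcal N_n$ if and only if $\sum_{J\subset J'}\Xi_J'=0$. By assumption this holds for $J'=\Sigma_0$. Since $\xi$ is faithful on $\mu$ and $\xi\neq\xi^{-1}$, each non-zero $\Xi_J'$ generates over $k$ a faithful irreducible representation of $\Gal(\mathcal K_J/\mathcal K)$. Different fields $\mathcal K_J$ thus give non-isomorphic representations of the Galois group of their compositum. Hence the sum also vanishes when $J'$ is the union of the $J$ with $\mathcal K_J=\mathcal K_{J_1}$. This set $J'$ does not depend on $\nu$, so $1_{J'}\mathcal N_n\subset\mathcal N_n$. By Step 2 it contains $g_1$ and not $g_2$.
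\end{proof}

\subsection{Proof of the generation theorem}
Let $\mathcal M\subset C(\Sigma,\TT_1)$ be the subgroup generated by the functions in Theorem \ref{gen}. Let $\Sigma_0$ be a congruence class of $\Sigma$ modulo $p$. We claim that $\mathcal M$ contains $C(\Sigma_0,\TT')$, extended by zero. Right translation of $\Sigma$ only permutes the points $P$, so we may assume that $\Sigma_0=\Sigma\cap G_1$.

Let $\Phi$ be the group of $h\in C(\Sigma,\OO(\ZZ_{\{2\}}))$ with $\cl\circ h\in\mathcal M$. It is open, hence closed. By (\ref{kappa2}) it contains $g\mapsto\eta^{q^j}m_g^*\lambda$ whenever $\lambda\in\mathcal R$ and $d(q-1)$ divides $j$. Consider
\[
\lambda_1=z_1^{q-1}\prod_{\tau\in k\setminus\mathbf F_p}(z_2-\tau z_1)^p\in\mathcal R,
\]
and put $\tau_g=l_2/l_1\in k\setminus\mathbf F_p$. On $\ZZ_{\{2\}}$ we have $|w_0|^p<|w_1|<|w_0|$. By (\ref{lead}), the dominant term of $m_g^*(z_2-\tau_gz_1)$ is a multiple of $w_1$, and that of every other linear factor is a multiple of $w_0$. Since $w_0^{p^3-p-1}w_1^p=\eta^{1-q}$, the function $u_g=\eta^{q-1}m_g^*\lambda_1$ is an element of $k^\times$ times a principal unit.

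Let $j$ tend to infinity through multiples of $d(q-1)$. The integers $n_j=(q^j-1)/(q-1)$ are divisible by $q-1$, and tend to $-1/(q-1)$ in $\Z_p$. So
\[
\eta^{q^j}m_g^*\lambda_1^{n_j}=\eta\,u_g^{n_j}
\]
converges, uniformly in $g$, to a unit $e_g'$. Because $n_j\to\infty$, it follows that $\Phi$ contains $e'\mathcal S$, where $\mathcal S$ is the closure of the image of the ring $\mathcal R[1/\lambda_1]$.

The ring $\mathcal S$ contains $\tau_g=\lim m_g^*(z_2/z_1)^{q^i}$. We have $\tau_g=\zeta$ on $\Sigma_0$, and $\tau_g\notin\{\zeta,\zeta^p\}$ elsewhere, since $\Sigma$ is a transversal. Taking polynomials in $\tau_g$ over $\mathbf F_p$, we see that $\mathcal S\supset k\cdot1_{\Sigma_0}$. As $Y_0Y_1$ divides $\lambda_1$, the ring $1_{\Sigma_0}\mathcal S$ contains all the $m_g^*Y_i^{\pm1/p^n}$, and also $e_g/e_g'=\lim m_g^*(\lambda_0/\lambda_1)^{n_j}$.

Thus $\mathcal M$ contains $1_{\Sigma_0}\cl(e_g\,m_g^*\lambda)$ for every Laurent polynomial $\lambda$ in the $Y_i^{1/p^n}$ over $k$. The function $e_g\,m_g^*\lambda$ is defined on $\ZZ_{[2,p]}$, so its class may be computed on $\CC_+$. These $\lambda$ are dense in $\OO(\partial D)$, and the claim follows from Proposition \ref{sep}.

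We now know that $\mathcal M\supset C(\Sigma,\TT')$. By (\ref{kappa}), $\mathcal M$ is stable under $c^{-1}\varphi_s$. Since $\varphi_t\varphi_s\TT'=\TT'$, it follows that $\mathcal M\supset C(\Sigma,\varphi_t^{-j}\TT')$ for all $j\geq0$. Proposition \ref{inv} completes the proof of Theorem \ref{gen}.\qed

\section{Rigidity of global units}\label{global}

In this section $E$ is an elliptic curve over $\Q$ without complex multiplication, with good supersingular reduction at $p$. The field $K$ is Galois over $\Q$ and unramified at $p$. We fix a finite set $\bad$ of primes different from $p$, containing those of bad reduction. We take for $L'$ a factor of $K\otimes L$.

Embed $\overline\Q$ in $\overline\Q_p$, and identify $E[p^\infty]$ with $\FF[p^\infty]$. Put $Q_n=\Q(E[p^n])$. Then $\mathcal G=\Gal(Q_\infty/\Q)$ contains $N$, and is open in $G$ by Serre's theorem \cite{se}. Choose sets $\Sigma_n\ni1$ of representatives for the cosets $Ng$ in $\Gal(Q_n/\Q)$, such that $\Sigma_{n+1}$ maps to $\Sigma_n$. Then $\Sigma=\varprojlim\Sigma_n$ is a transversal. Put $A_n=K\otimes_\Q Q_n$ and $B_n=K\otimes_\Q L_n$. We have
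\[
A_n\otimes\Q_p\simeq B_n^{\Sigma_n},\qquad a\mapsto(ga)_g.
\]

\subsection{Two rank estimates}
We use Harris's formula \cite[Theorem 2.1]{blls}. If $M$ is a finitely generated $\Z_p[[G_j]]$-module of rank $r$, its $G_n$-coinvariants have $\Z_p$-rank $r[G_j:G_n]+O(p^{3n})$. The same holds for $\Gamma_1$ and its congruence subgroups, with error $O(p^n)$.

Let $\mathcal U_n$ be the group of units of $A_n$ away from $\bad\cup\{p\}$, tensored with $\Z_p$. Let $\mathcal U$ be the group of norm-coherent sequences $u_n\in\mathcal U_n$ which are trivial in $(A_n\otimes\Q_l)^{\times\wedge}$ for all $l\in\bad$.

\begin{lem}\label{norms}
The cokernel of $\mathcal U\to\mathcal U_n$ has rank $O(p^{3n})$.
\end{lem}

\begin{proof}
Take $j\geq1$ with $G_j\subset\mathcal G$. There is a bounded complex $P^\bullet$ of finite free $\Z_p[[G_j]]$-modules whose $G_n$-coinvariants compute the cohomology of $\Z_p(1)$ over the ring of $(\bad\cup\{p\})$-integers of $A_n$, compatibly with corestriction \cite[Proposition 1.6.5]{fk}. In degree $1$ this cohomology is $\mathcal U_n$. Let $Z^1\subset P^1$ be the module of cocycles. Apply Harris's formula to $P^1/Z^1$ and to the cokernel of $P^1\to P^2$. It shows that the image of $Z^1$ has corank $O(p^{3n})$ in the cocycles of $P^1_{G_n}$. This proves the lemma with $\varprojlim\mathcal U_n$ in place of $\mathcal U$.

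For $l\in\bad$, the module $\varprojlim(A_n\otimes\Q_l)^{\times\wedge}$ is a finite sum of modules induced from finitely generated $\Z_p$-modules over infinite decomposition groups, so it has rank $0$. Hence so does $(\varprojlim\mathcal U_n)/\mathcal U$, and we apply Harris's formula once more.
\end{proof}

The next lemma is a standard kind of application of transcendence theory to $p$-adic regulators.

\begin{lem}\label{wald}
Let $Z\subset\Q_p$ be a number field with more than $h$ complex places, and let $Z'/Z$ be Galois of degree $n$. The image of $\OO_{Z'}^\times\otimes\Z_p$ in $(Z'\otimes_Z\Q_p)^{\times\wedge}$ has rank at least $nh/(h+1)$.
\end{lem}

\begin{proof}
Waldschmidt's theorem (\cite[Th\'eor\`eme 2.1.p]{wa}; see \cite{d} for this form) says the following. If an $m\times n$ matrix of $p$-adic logarithms of algebraic numbers has rank less than $mn/(m+n)$, then after rational changes of bases it has a zero block of size $m'\times n'$ with $m'/m+n'/n>1$.

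Let $\Lambda=\Q[\Gal(Z'/Z)]$. By Dirichlet's theorem, $\OO_{Z'}^\times\otimes\Q$ contains a copy of $\Lambda^h$. Choose units $u_i$ forming a $\Q$-basis of it, and consider the $hn\times n$ matrix $(\log\sigma u_i)$, where $\sigma\in\Gal(Z'/Z)$. A unit with logarithm zero is a root of unity. So a zero block gives a subspace of $\Lambda^h$ of dimension $m'$ killed by a left ideal of dimension at least $n'$. As $\Lambda$ is semisimple, $m'\leq h(n-n')$, that is, $m'/(hn)+n'/n\leq1$. The rank is therefore at least $nh/(h+1)$.
\end{proof}

\subsection{Power series with global values}
Put $R=\OO_K\otimes\Z_p$. The ring $R[[X]]$ embeds in
\[
\mathfrak F=\varprojlim\OO(E[p^n]_K)\otimes\Q_p,
\]
which is the ring of $N$-equivariant functions $E[p^\infty]\to B_\infty$. It is compact for the topology of pointwise convergence. Call $F\in\mathfrak F$ \emph{global} if, for each $n$, its restriction to $E[p^n]$ is a $\Q_p$-linear combination of logarithms of elements of the \'etale algebra $\OO(E[p^n]_K)$ which are units away from $\bad$. The global functions form a closed subspace, stable under $\Tr$ and under $[a]^*$ for $a\in\Z$.

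\begin{thm}\label{rigid}
If $H\in R[[X]]$ is odd and global, then $\vartheta^nH$ tends to $0$.
\end{thm}

\begin{proof}
Suppose not. By compactness, the set of limit points of $(\vartheta^nH)$ contains a non-zero element and is mapped onto itself by $\vartheta$. So there are odd global series $H_j\in R[[X]]$ with $\vartheta H_{j+1}=H_j$ and $H_0\neq0$.

Let $\mathcal I=\varprojlim B_n^{\times\wedge}$, the limit being taken along norms. This is a finitely generated $\Z_p[[\Gamma_1]]$-module of rank $r_0=[B_1:\Q_p]$ (see \cite{wi}). By local duality, Hilbert symbols define a pairing $\langle\,,\rangle$ which identifies $\mathcal I$ with $\Hom(B_\infty^{\times\wedge},\Z_p(1))$. Let $\mathcal I_0\subset\mathcal I$ be the submodule orthogonal to all the elements $\exp(pH_0(P))$.

\smallskip
\emph{Step 1: $\mathcal I_0$ has rank less than $r_0$.} Otherwise there is a non-zero measure $\nu\in\Z_p[[\Gamma_1]]$ which kills the classes of all the $\exp(pH_0(P))$. The map $B_n^{\times\wedge}\to B_\infty^{\times\wedge}$ has finite kernel, since $H^1(\Gal(L_\infty/L_n),\Z_p(1))$ is finite. So the integral power series $\int H_0([\gamma]X)\,d\nu(\gamma)$ vanishes at all torsion points, and is therefore zero.

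Expand $H_0=\sum a_i\log_\FF(X)^i$. Infinitely many $a_i$ are non-zero, since otherwise the odd series $H_0$ would vanish at all torsion points. For these $i$ we have $\int\gamma^id\nu=0$. This integral is given by a power series in $i$ converging on $\Z_p$, which must then be zero. Thus $\nu$ kills all powers of $\log\gamma$. They span a dense subspace of $C(\Gamma_1,L)$, so $\nu=0$, a contradiction.

\smallskip
\emph{Step 2: for $u\in\mathcal U$, every component of $u_n$ in $(B_n^{\times\wedge})^{\Sigma_n}$ lies in the image of $\mathcal I_0$.} Let $J$ be the fibre of $\Sigma\to\Sigma_n$ over $g$. At each level $n'\geq n$, multiply the components of $u_{n'}$ indexed by $J$. This gives an element $u_J\in\mathcal I$, whose term of level $n$ is the $g$-component of $u_n$. For a locally constant function $b:\Sigma\to B_\infty^{\times\wedge}$, put $\rho_u(b)=\sum_J\langle b|_J,u_J\rangle$, using any fine enough partition into such fibres.

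This is the sum of the Hilbert symbols of $b$ and $u$ at all places above $p$. Since $u$ is locally trivial above $\bad$, the reciprocity law shows that $\rho_u$ kills every $\mathcal U_{n'}$. As $H_j$ is global and $\Z_p(1)$ is torsion-free, $\rho_u$ kills each function $g\mapsto\exp(pH_j(gP))$.

Apply Theorem \ref{gen}, and then the map (\ref{spec}) on each factor of $K\otimes L$. Modulo $p^r$, the function equal to $\exp(pH_0(P))$ on $J$ and trivial elsewhere lies in the group generated by the preceding functions. This holds for every $r$, so $\langle\exp(pH_0(P)),u_J\rangle=0$. Hence $u_J\in\mathcal I_0$.

\smallskip
\emph{Step 3: comparison of ranks.} Let $Z_j\subset\Q_p$ be the subfield of $Q_j$ fixed by $N$. The complex conjugations in $\mathcal G$ form a manifold of dimension $2$. The elements of $N$ with eigenvalues $1$ and $-1$ form one of dimension $1$. So some $Z_j$ has a complex place. Since $[Z_j:\Q]\to\infty$, we can fix $j$ such that $Z_j$ has more than $r_0$ complex places.

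The algebra $A_n\otimes_{Z_j}\Q_p$ is a product of $O(p^{2n})$ of the factors $B_n$. By Step 1 and Harris's formula, the image of $\mathcal I_0$ in each has rank at most $(1-1/r_0)[B_n:\Q_p]+O(p^n)$. By Step 2 and Lemma \ref{norms}, the image of $\mathcal U_n$ in $(A_n\otimes_{Z_j}\Q_p)^{\times\wedge}$ has rank at most
\[
(1-1/r_0)[A_n:Z_j]+O(p^{3n}).
\]
By Lemma \ref{wald}, applied to each field factor of $A_n$, this rank is at least $(1-1/(r_0+1))[A_n:Z_j]$. Since $[A_n:Z_j]$ grows like $p^{4n}$, these bounds are incompatible.
\end{proof}

\section{Applications}

We now deduce Theorems \ref{intro1} and \ref{intro2}.

\subsection{Injectivity}\label{inj}

\begin{proof}[Proof of Theorem \ref{intro1}]
The groups $E(K_v)^\wedge$ are torsion-free, so we may assume that $\Psi_p(x)=0$. Choose $\bad$ as in Section \ref{global} and restrict to $\Spec\OO_K[1/\bad]$, over which $E$ extends to an abelian scheme $\mathcal E$. Class invariants commute with base change there, so we may replace $K$ by its Galois closure. We then use the notation of Section \ref{global}.

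A point $x'\in E(K)$ defines an extension $\Omega_{x'}$ of $\mathcal E$ by $\mathbf G_{\rm m}$, which we write multiplicatively. Its class invariant of level $p^n$ vanishes exactly when $\Omega_{x'}$ has a section $f$, as a scheme, over $\mathcal E[p^n]$. The pairs $(x',f)$ form a finitely generated abelian group $\mathcal P_n$. To such a pair we attach the units
\[
P\mapsto f(P)^{p^n},\qquad P\mapsto f(aP)f(P)^{-a}\quad(a\in\Z)
\]
on $\mathcal E[p^n]$. They depend homomorphically on the pair. By compactness, $x$ lifts to an element $(x,f)$ of $\varprojlim\mathcal P_n\otimes\Z_p$. The formula
\[
F(P)=p^{-n}\log\bigl(f(P)^{p^n}\bigr)\qquad(P\in E[p^n])
\]
is independent of $n$, and defines a global function $F\in\mathfrak F$.

Let $\mathcal L\subset\mathfrak F$ be the $\Q_p$-span of the logarithms of the units of $R[[X]]$. It contains $\mathcal B=R[[X]][1/p]$. Since $R[[X]]=\varprojlim\OO(\mathcal E[p^n])\otimes\Z_p$, the second family of units shows that
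\begin{equation}\label{cocycle}
[a]^*F-aF\in\mathcal L\qquad(a\in\Z).
\end{equation}
We claim that $F\in\mathcal L$. Coleman's norm operator \cite{co} acts on $R[[X]]^\times$, and modulo $p$ it raises the coefficients to the power $q$. Hence $\Tr\mathcal L\subset\mathcal L$ and $(\Tr^d-1)\mathcal L\subset\mathcal B$. Taking $a=\varpi$ in (\ref{cocycle}) and applying $\Tr$, we get $(1-\vartheta)F\in\mathcal L$. Taking $a=-1$, we see that $F$ is congruent to its odd part $F^-$ modulo $\mathcal L$.

Put $F'=(\Tr^d-1)F^-$. This function is odd and global, and
\[
F'\equiv(\varpi^d-1)F\pmod{\mathcal L},\qquad(1-\vartheta)F'\in\mathcal B,\qquad[a]^*F'-aF'\in\mathcal B.
\]
Take $a=1+p$. By Theorem \ref{rigid}, $([a]^*-a)\vartheta^nF'$ tends to $0$. On functions on a given $E[p^i]$, the operator $[a]^*$ has finite order, so $[a]^*-a$ is invertible. Thus $\vartheta^nF'$ tends to $0$, and
\[
F'=\lim_n\sum_{i<n}\vartheta^i(1-\vartheta)F'.
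\]
The partial sums stay in a compact set $p^{-b}R[[X]]$. So $F'\in\mathcal B$, which proves the claim.

We can now write $p^bF=\log u$ for some $b\geq0$ and some $u\in R[[X]]^\times$. For $P\in E[p^n]$, the element $f(P)^{p^{n+b}}$ is then a root of unity times $u(P)^{p^n}$, so it is a $p^n$-th power in $B_\infty$. By the construction of the Weil pairing, the class of $f(P)^{p^n}$ modulo $p^n$-th powers is, up to sign, the pairing of $P$ with the Kummer class of $x$. So the Kummer class of $p^bx$ vanishes in $H^1(L'L_\infty,E[p^n])$, for every embedding of $K_v$ in $L'$.

The element $-1\in\Gamma$ is central in $\Gal(L'L_\infty/K_v)$ and acts by $-1$ on $E[p^n]$, so this group has no cohomology with values in $E[p^n]$. Hence $p^bx$ vanishes in $E(K_v)/p^n$ for all $n$, and $x$ vanishes in $E(K_v)^\wedge$. The last assertion of the theorem follows, because $E(K_v)\to E(K_v)^\wedge$ has finite kernel and $\psi_{p^n}(x)$ is a restriction of $\psi_{p^{n+1}}(x)$.
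\end{proof}

\subsection{Characterisation of torsion points}\label{tors}

\begin{proof}[Proof of Theorem \ref{intro2}]
That (i) implies (ii) is \cite[Th\'eor\`eme 1.1]{g2}, and (ii) clearly implies (iii). Assume (iii). This condition persists after a finite extension of $K$, so we may suppose that $E$ is the base change of a curve over $\Q$. By \cite{e}, that curve has infinitely many primes of good supersingular reduction. Choose one, $p\geq5$, which is unramified in $K$. Then $\Psi_p(x)$ has finite order, and Theorem \ref{intro1} shows that $x$ is a torsion point.
\end{proof}

\end{document}
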